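\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Spec}{Spec}
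\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\trdeg}{trdeg}

\title{Zilber--Pink modulo $p$ and de Rham periods of smooth projective families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a smooth projective family over a variety $S$ over a $p$-adic field, with simple monodromy and generically immersive period map. Call a point of $S$ \emph{$p$-atypical} if the flag variety of its local Galois group is smaller than the period domain by more than $\dim S$ dimensions. We prove that, in every integral model of $S$, the reductions of the $p$-atypical points are nowhere dense in the special fiber. Nothing is assumed about the prime, the reduction of the family, or the ramification of the points. The proof uses jets over $B_{\dR}^+$ in place of arithmetic jets. As applications, the regular differentials of \emph{any} lift of a general curve of genus $g$ generate a sub-isocrystal of rank at least $2g-3$, and \emph{no} lift of a general hypersurface of even dimension $w\ge4$ and degree at least $w+2$ has a nonzero primitive algebraic class.
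\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a complete discrete valuation ring $R$ of mixed characteristic $(0,p)$, with fraction field $K$ and perfect residue field $k$. For an abelian scheme $A/R$ of relative dimension $g$, Borger and Saha \cite{BS} built a filtered isocrystal from Buium's delta characters \cite{Bui95}. Over $R=W(\mathbb F_q)$, Pandit \cite{Pan} identified it with the part of crystalline cohomology that Frobenius generates from $H^0(A,\Omega_A)$. He asked what kind of stratification its rank, the \emph{delta rank}, induces on moduli.

Over $\Z_p$, a drop in the delta rank imposes equations with coefficients in $\Q_p$ on the de Rham periods of $A$. An extra endomorphism imposes such equations too, and so does an algebraic cycle on any smooth projective variety. We study the following questions.
\begin{itemize}
\item[(1)] In a family of abelian schemes, where are the fibers for which $H^0(A,\Omega_A)$ generates a small sub-isocrystal?
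\item[(2)] In an arbitrary family, where are the fibers whose periods satisfy more equations than the base has dimensions?
\item[(3)] Can a general hypersurface in characteristic $p$ be lifted so as to carry a new algebraic cycle?
\end{itemize}

These are problems of unlikely intersections, the main Diophantine subject of delta geometry. Following Raynaud \cite{Ray}, the $p$-adic method first shows that the reductions of the unlikely points are sparse. Buium \cite{Bui96} did this with arithmetic jets for torsion points on curves, and Buium--Poonen \cite{BP} treated modular points. Dogra \cite{Dog}, Dogra--Pandit \cite{DP} and Dogra--Saha \cite{DS} have carried the method to the Zilber--Pink conjecture in tori and abelian varieties. In these works the jets control the unramified points. Ramified points need a separate argument, which for curves goes back to Coleman \cite{Col}.

For general families with good reduction, Maulik and Poonen \cite{MP} proved that the locus where the Picard number jumps is nowhere dense in the $p$-adic topology. Such a locus can still meet every residue disc. In the local theory of admissible pairs, Howe and Klevdal showed that the Hodge generic locus contains the weakly Shilov points \cite{HK2}, and that special points can be Zariski dense in non-special subvarieties \cite{HK3}.

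The global prediction is the Zilber--Pink conjecture for variations of Hodge structure. Baldi, Klingler and Ullmo \cite{BKU} proved its geometric part, which leaves out isolated atypical points. Proofs have been announced for abelian varieties \cite{OA1} and for mixed Shimura varieties \cite{OA2}; we have not examined these and do not use them. Our theorem concerns families of any weight and a purely local condition, which need not come from any Hodge class.

\subsection{Main results}
Let $S$ be a smooth geometrically connected $K$-variety of dimension $d\geq1$, let $f:\cX\to S$ be smooth and projective, and fix a degree $w$. Descend $f$ to a countable subfield $F\subset K$ and embed $F$ in $\CC$. Let $G$ be the connected algebraic monodromy group of $R^wf_*\Q$, let $\check D$ be the $G(\CC)$-orbit of a Hodge flag, and put $N=\dim\check D$. The variety $\check D$ is a product indexed by the $\Q$-simple factors of $G^{\mathrm{ad}}$. We assume throughout:
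\begin{itemize}
\item[(H)] $G\ne1$, and the period map to each of these factors is generically an immersion.
\end{itemize}

For $x\in S(\overline K)$, let $G_x$ be the Zariski closure of the image of the Galois group of $K(x)$ acting on $V_x=H^w(\cX_{\bar x},\Q_p)$. Put
$$\nu(x)=\dim\big(D_{\dR}(\Lie G_x)/\Fil^0\big).$$
This is the dimension of the $G_x$-orbit of the Hodge flag. We call $x$ \emph{$p$-atypical} if $\nu(x)+d<N$. A \emph{model} of $S$ is an integral, separated, flat $R$-scheme of finite type whose generic fiber contains $S$ as an open subscheme.

\begin{theorem}\label{intro-1}
Let $\cS$ be any model of $S$. There is a dense open subset of $\cS_k$ which contains the reduction of no $p$-atypical point.
\end{theorem}

\noindent This is Corollary \ref{main-cor}. The model may be singular, the family need not extend to it, and the points may be arbitrarily ramified.

The inequality $\nu(x)+d<N$ is optimal. On the Siegel variety we have $d=N$, and canonical lifts have $\nu=0$ and dense reductions. It is also necessary to reduce modulo $p$, because the $p$-atypical points can be Zariski dense in $S$ (Remark \ref{example}).

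We deduce the theorem from a statement about the Berkovich space $S^{\an}$. A basis of $V_x$ turns the Hodge filtration into a $B_{\dR}$-point $\Pi(x)$ of a flag variety $\cF$ over $\Q_p$, which we call the \emph{period} of $x$.

\begin{theorem}\label{intro-2}
Fix $\delta\geq1$. Let $\Sigma_\delta$ be the set of $x\in S(\overline K)$ such that $\Pi(x)$ lies on a closed $\Q_p$-subvariety of $\cF$ of dimension less than $N-d$ and degree at most $\delta$. Then the closure of $\Sigma_\delta$ in $S^{\an}$ contains no divisorial point.
\end{theorem}

\noindent This is Theorem \ref{main}. We now state the applications to questions (1) and (3). For an abelian scheme $A$ over the ring of integers of a finite extension $K'/K$, let $r(A)$ be the rank of the smallest sub-isocrystal of $H^1_{\mathrm{cris}}(A_0)$ whose $K'$-span contains $H^0(A,\Omega_A)$. We use the absolute Frobenius, whereas \cite{Pan} uses the $q$-power Frobenius. Over $\Z_p$ the two agree, and $r(A)$ is the delta rank.

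\begin{theorem}\label{intro-3}
\begin{itemize}
\item[(1)] Let $A$ be a polarized abelian scheme over a model $\cS$, with monodromy group $\mathrm{Sp}_{2g}$ and generically finite moduli map. Let $c\leq g$ satisfy $cg-\binom c2>d$. Then the points with $r(A_x)\leq2g-c$ have nowhere dense reductions in $\cS_k$.
\item[(2)] For every $p$ and $g\geq4$ there is a dense open subset of $\mathcal M_{g,\bar k}$ such that every lift $X$ of a curve in it, over any finite extension of $K$, has $r(\mathrm{Jac}\,X)\geq2g-3$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{intro-4}
Let $w\geq4$ be even and let $n\geq w+2$. For every $p$ there is a dense open set of hypersurfaces of degree $n$ in $\mathbb P^{w+1}_{\bar k}$ with the following property. If $X$ is a hypersurface lifting one of them over a finite extension of $K$, then $H^w_{\mathrm{prim}}(X_{\overline K},\Q_p(w/2))$ contains no nonzero class fixed by an open subgroup of the Galois group. In particular it contains no nonzero algebraic class.
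\end{theorem}

\noindent Theorem \ref{intro-4} includes sextic fourfolds, where a Hodge class imposes $427$ conditions on $426$ moduli.

Our open sets are not effective, and for $d>1$ we do not prove that the reductions are finite in number. Nor do we prove the Zilber--Pink conjecture for variations of Hodge structure itself.

The idea of the proof is as follows. Arithmetic jets are lifts of a point along $W(k)\to k$. We use lifts along $B_{\dR}^+(C)\to C$ instead, and every algebraic point has a canonical one, however ramified it is. Suppose that points of $\Sigma_\delta$ converge to a divisorial point $\eta$. Their canonical lifts need not converge. Nevertheless, a Fitting ideal argument shows that $\eta$ has a lift, over a finite extension of $B_{\dR}^+$, whose period lies on a small $\Q_p$-variety. The residue field at $\eta$ is imperfect, so this lift has infinitely many Galois conjugates. We interpolate the conjugates and contradict the Ax--Schanuel theorem. The use of complex Ax--Schanuel for $p$-adic periods follows Lawrence and Venkatesh \cite{LV}.

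\subsection{Organization of the paper}
Section \ref{S1} contains two elementary lemmas and the three theorems that we import. Section \ref{S2} studies periods at a divisorial point. Section \ref{S3} passes to the limit in period relations and proves Theorems \ref{intro-1} and \ref{intro-2}. Section \ref{S4} proves Theorems \ref{intro-3} and \ref{intro-4}.

\section{Notation}
In addition to $R,K,k,F,S,d,N$, we use the following symbols.
\begin{align*}
\CC_K&=\text{the completion of }\overline K\\
\Gamma_E&=\text{the absolute Galois group of a field }E\\
H&=\text{the filtered bundle $R^wf_*\Omega^\bullet_{\cX/S}$ with its connection, of rank }h\\
\cF&=\text{the variety of flags in $\Q^h$ of the type of the Hodge filtration}\\
\mathsf R_n&=\text{the $\Z_p$-module of forms of degree $n$ in Pl\"ucker coordinates}\\
v_0&=\text{the Pl\"ucker vector of the standard flag}\\
\BB(E)&=B_{\dR}^+(E),\text{ for a perfectoid $\CC_K$-algebra }E\\
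\cO(E)&=\BB(E)[[X_1,\dots,X_d]]\\
t&=\text{Fontaine's period of }\Z_p(1).
\end{align*}
The element $t$ is a nonzerodivisor in $\BB(E)$, and $\BB(E)/t=E$. The group $\GL_h$ acts linearly on Pl\"ucker vectors. Subvarieties of $\cF$ are reduced and may be reducible; the degree of such a subvariety is the sum of the degrees of its components.

\section{Preliminaries}\label{S1}

\subsection{Divisorial points}
A point $\eta\in S^{\an}$ is \emph{divisorial} if it is given by a discrete valuation of $K(S)$ whose residue field is finitely generated of transcendence degree $d$ over $k$. We write $\cH(\eta)$ for the completion of $K(S)$ at $\eta$.

\begin{lemma}\label{models}
Let $\Sigma\subset S(\overline K)$, and let $\cS$ be a model. If the reductions of the $\cS$-integral points of $\Sigma$ are dense in a component of $\cS_k$, then the closure of $\Sigma$ in $S^{\an}$ contains a divisorial point.
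\end{lemma}

\begin{proof}
Let $\zeta$ be the generic point of the component, and let $\Spec B$ be an affine neighborhood of $\zeta$. Let $Z$ be the closure of $\Sigma\cap(\Spec B)(\cO_{\overline K})$ in $(\Spec B_K)^{\an}$. It is compact.

For $b\in B\setminus\zeta$, the closed set $Z\cap\{|b|=1\}$ is nonempty. Since $B\setminus\zeta$ is multiplicative, these sets have a common point $\eta$. The prime ideal $\{b:|b(\eta)|<1\}$ contains $p$ and is contained in $\zeta$, so it equals $\zeta$. Hence $\eta$ is one of the valuations given by the normalization of the one-dimensional excellent ring $B_\zeta$. These are divisorial.
\end{proof}

\subsection{The period of a point}
We have $V_x\otimes B_{\dR}=D_{\dR}(V_x)\otimes_{K(x)}B_{\dR}$, and $\Pi(x)$ is the flag $\Fil^\bullet D_{\dR}(V_x)\otimes_{K(x)}B_{\dR}$. Changing the basis of $V_x$ moves it by an element of $\GL_h(\Q_p)$, so the set $\Sigma_\delta$ is well defined.

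\begin{lemma}\label{degree}
There is an integer $\delta$, depending only on $\cF$, such that each $\Pi(x)$ lies on a $\Q_p$-subvariety of $\cF$ of dimension $\nu(x)$ and degree at most $\delta$.
\end{lemma}

\begin{proof}
The functor $D_{\dR}$ defines an exact tensor filtration on the representations of $G_x$, after extension of scalars to $B_{\dR}$. Over an algebraic closure of $B_{\dR}$ this filtration is split by a cocharacter of $G_x$ \cite{Zie}. The cocharacter is $G_x^\circ$-conjugate to a cocharacter $\mu$ of a fixed maximal $\Q_p$-torus of $G_x^\circ$. So $\Pi(x)$ lies in the orbit $G_x^\circ\cdot\Fil(\mu)$, which is defined over $\overline{\Q}_p$.

Let $\mathfrak u\subset\Lie G_x\otimes\overline{\Q}_p$ be the sum of the negative weight spaces of $\mu$. It has dimension $\nu(x)$ and consists of nilpotent matrices. The map $u\mapsto\exp(u)\Fil(\mu)$ identifies $\mathfrak u$ with a dense open subset of the orbit. This map is given by polynomials of bounded degree in at most $h^2$ variables, so the closure of the orbit has bounded degree. Finally, $\mu$ has at most $h!$ Galois conjugates, since they all have the same weights on $V_x$. Take the union of the conjugate orbit closures.
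\end{proof}

\subsection{Earlier known results}

\begin{theorem}[Bakker--Tsimerman {\cite[Theorem 1.1]{BT}}]\label{BT}
Let $Z$ be a smooth connected complex variety with a polarized integral variation of Hodge structure. Let $\check D_Z$ be the orbit of a Hodge flag under the connected algebraic monodromy group. Suppose that an irreducible analytic germ $\mathcal C\subset Z$ is Zariski dense, and that the local period map sends it into a subvariety $Y\subset\check D_Z$. Then $\dim\mathcal C\leq\dim Z-\mathrm{codim}\,Y$.
\end{theorem}

Call a connected affinoid $U\subset S^{\an}$ with ring $A$ \emph{small} if it satisfies two conditions. First, $H|_U$ has a basis adapted to the Hodge filtration. Second, there is a map $(T_1,\dots,T_d)$ from $U$ to the torus $|T_j|=1$ which is a composite of rational embeddings and finite \'etale maps. Every point of $S^{\an}$ has a neighborhood which is a finite union of small affinoids.

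Let $\widetilde A$ be the completed ring of the universal pro-finite-\'etale cover of a small $U$. It is a perfectoid $\CC_K$-algebra and contains compatible systems $T_j^\flat$ of $p$-power roots of the $T_j$. Fix a basis of $R^wf_*\Q_p$ on this cover, and let $\rho:\pi_1(U)\to\GL_h(\Q_p)$ be the monodromy representation.

\begin{theorem}[Scholze {\cite[Proposition 6.10 and Theorem 8.8]{Sch}}]\label{Sch}
The value of the period sheaf $\cO\BB_{\dR}^+$ on this cover is $\cO(\widetilde A)$, where $X_j=T_j-[T_j^\flat]$. The structure map $A\to\cO(\widetilde A)$ is $\pi_1(U)$-invariant and carries $\partial/\partial T_j$ to $\partial/\partial X_j$. There is an isomorphism
$$H(U)\otimes_A\cO(\widetilde A)[1/t]\simeq\Q_p^h\otimes\cO(\widetilde A)[1/t]$$
compatible with connections, filtrations and the action of $\pi_1(U)$.
\end{theorem}

\begin{theorem}[Hyodo \cite{Hyo}; see {\cite[Theorem 3.8]{He}}]\label{Hyo}
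Let $\cH$ be a complete discretely valued field of mixed characteristic $(0,p)$, and let $C_0$ be its completed algebraic closure. Let $\widehat\Omega_{\cH}=(\Omega_{\cO_{\cH}/\Z_p})^\wedge[1/p]$. There is an isomorphism $\widehat\Omega_{\cH}\simeq H^1(\Gamma_{\cH},C_0(1))$ which sends $d\log u$ to the Kummer class of $u$, for every $u\in\cO_{\cH}^\times$.
\end{theorem}

\section{De Rham periods at a divisorial point}\label{S2}

\subsection{A differential form of Ax--Schanuel}
We write $L^\partial$ for the constants of a differential field $(L,\partial)$.

\begin{lemma}\label{AS}
Suppose that $F\subset L^\partial$. Let $s\in S_F(L)$ lie over the generic point of $S_F$, and assume $s\notin S_F(L^\partial)$. Suppose that $s^*H$ has a horizontal basis, and let $\Pi\in\cF(L)$ be the Hodge flag in this basis. Then
$$\trdeg_{L^\partial}L^\partial(\Pi)>N-d.$$
\end{lemma}

\begin{proof}
Suppose that $\Pi$ lies on a variety $Y$ over $L^\partial$ with $\dim Y\leq N-d$. We may assume that $L$ is countable. Since $s$ is generic, there is an $F$-embedding $\iota:L\to\CC$ for which $s_0=\iota(s)$ is Hodge generic and the period maps in (H) are immersive at $s_0$.

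Apply the differential homomorphism $a\mapsto\sum_n\iota(\partial^na)y^n/n!$ from $L$ to $\CC[[y]]$. It turns $s$ into a nonconstant formal arc at $s_0$ whose period lies in $\iota Y$. Hence the analytic preimage of $\iota Y$ under the local period map has positive dimension at $s_0$. Choose an irreducible curve germ $\mathcal C$ through $s_0$ in this preimage. Let $Z$ be the smooth locus of its Zariski closure, and let $M\subset G$ be the connected monodromy group of $Z$.

A very general point of $\mathcal C$ is Hodge generic in $S$, because $s_0$ is. So $Z$ and $S$ have the same generic Mumford--Tate group. By Andr\'e's theorem \cite{And}, this group normalizes $M$; in particular $M$ is normal in $G$. If $M$ had trivial image in a $\Q$-simple factor of $G^{\mathrm{ad}}$, the corresponding period map would be constant on $\mathcal C$. That is impossible, so $M=G$ and $\check D_Z=\check D$. Theorem \ref{BT}, applied to $\iota Y\cap\check D$, now gives $1\leq\dim Z-d\leq0$.
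\end{proof}

\subsection{The period matrix}
Fix a small affinoid $U$ and an adapted basis of $H|_U$. Let $\Omega_j\in M_h(A)$ be the connection matrices. Let $P\in\GL_h(\cO(\widetilde A)[1/t])$ express this basis in terms of the \'etale basis. By Theorem \ref{Sch},
\begin{equation}\label{P}
\partial P/\partial X_j=P\Omega_j,\qquad\sigma(P)=\rho(\sigma)^{-1}P\quad(\sigma\in\pi_1(U)).
\end{equation}
Solving the differential equation recursively gives a factorization
\begin{equation}\label{factor}
P=\beta\Theta,\qquad\beta=P|_{X=0}\in\GL_h(\BB(\widetilde A)[1/t]),\qquad\Theta\in\GL_h(\cO(\widetilde A)).
\end{equation}
Thus all the poles in $t$ are in $\beta$. Put $v=\Theta v_0$, so that $\beta v$ is the Pl\"ucker vector of the Hodge flag. We keep the same letters for the images of these objects under any map of perfectoid algebras $\widetilde A\to E$.

Let $x\in U(\overline K)$, and choose a $\CC_K$-linear lift $\tilde x:\widetilde A\to\CC_K$. Pullback to $x$ is the homomorphism
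$$\ev_x:\cO(\widetilde A)\to B_{\dR}^+,\qquad X_j\mapsto T_j(x)-[T_j^\flat(\tilde x)]\in tB_{\dR}^+.$$
It is filtered and $\Gamma_{K(x)}$-equivariant. So the columns of $\ev_x(P)$ form an adapted basis of $D_{\dR}(V_x)$, and
\begin{equation}\label{special}
\Pi(x)=[\ev_x(\beta v)].
\end{equation}

\begin{lemma}\label{arcs}
Let $\widetilde A\to C$ be a map to a complete algebraically closed field, lying over a divisorial point $\eta\in U$. Let $C'\supset C$ be a field, and let $\partial$ be a derivation of $L=C'((z))$. Let $\alpha:\cO(C)\to C'[[z]]$ be a local homomorphism which induces the inclusion on residue fields. Assume that
\begin{equation}\label{chain}
\partial\alpha(\phi)=\sum_j\alpha(\partial\phi/\partial X_j)\,\partial\alpha(X_j)\qquad\text{for all }\phi\in\cO(C),
\end{equation}
and that some $\partial\alpha(X_j)$ is nonzero. Then the flag $[\alpha(v)]$ has transcendence degree greater than $N-d$ over $L^\partial$.
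\end{lemma}

\begin{proof}
The composite $A\to\cO(C)\to L$ defines a point $s\in S(L)$. By \eqref{chain}, the image of $K$ consists of constants. The point $s$ is generic, because it specializes modulo $z$ to $\eta$. Its derivative is the nonzero tangent vector $\sum_j\partial\alpha(X_j)\,\partial/\partial T_j$. The matrix $\Theta$ satisfies the differential equation in \eqref{P}. So $s^*H$ has a horizontal basis in which the Hodge flag is $[\alpha(v)]$, and Lemma \ref{AS} applies.
\end{proof}

\subsection{Lifts of a divisorial point}
Let $\eta\in U$ be divisorial. Put $\cH=\cH(\eta)$, let $C_0$ be its completed algebraic closure, and choose a lift $\widetilde A\to C_0$ of $\eta$. The lift gives a homomorphism $\Gamma_{\cH}\to\pi_1(U)$. The group $\Gamma_{\cH}$ acts compatibly on $\cO(C_0)$, fixing each $T_j$. For a closed $\Q_p$-subvariety $Y\subset\cF$, define the ideal
$$J_Y=\big(\Phi(\beta v):\Phi\text{ a form vanishing on }Y\big)\subset\cO(C_0)[1/t].$$
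By \eqref{P} we have $\sigma(J_Y)=J_{\rho(\sigma)Y}$ for $\sigma\in\Gamma_{\cH}$.

\begin{lemma}\label{orbit}
Every $a\in\BB(C_0)/t^2$ which lifts $T_1(\eta)$ has an infinite $\Gamma_{\cH}$-orbit.
\end{lemma}

\begin{proof}
Suppose that $a$ is fixed by $\Gamma_{\cH'}$ for a finite extension $\cH'/\cH$. Write $a=[T_1^\flat](1+b)$ with $b\in t\BB(C_0)/t^2=C_0(1)$. If $c$ is the Kummer cocycle of $T_1$, then $\sigma[T_1^\flat]\equiv[T_1^\flat](1+c(\sigma)t)$ modulo $t^2$. Hence $c(\sigma)t=b-\sigma(b)$ on $\Gamma_{\cH'}$. By Theorem \ref{Hyo}, $dT_1=0$ in $\widehat\Omega_{\cH'}$.

On the other hand, choose $u_1,\dots,u_d\in K(S)$ lifting a transcendence basis of the residue field. Then $\cH'$ is finite over the completion of $K(u_1,\dots,u_d)$ for the Gauss norm. So the $du_j$ form a basis of $\widehat\Omega_{\cH'}$, and $\Omega_{S/K}\otimes\cH'\simeq\widehat\Omega_{\cH'}$. Since $dT_1$ belongs to a basis of the left side, this is a contradiction.
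\end{proof}

\begin{theorem}\label{generic}
If $Y\subset\cF$ is a closed $\Q_p$-subvariety of dimension less than $N-d$, then $J_Y$ is the unit ideal.
\end{theorem}

\begin{proof}
Choose a coefficient field of $\BB(C_0)$ containing $\Q_p$, and use it to write $\BB(C_0)=C_0[[t]]$. This choice need not be continuous or equivariant.

Suppose that $J_Y$ lies in a maximal ideal, and let $\fq\subset\cO(C_0)$ be the contraction of that ideal. Then $\cO(C_0)/\fq$ is a one-dimensional complete local domain in which $t\neq0$. It is therefore finite over $C_0[[t]]$. Its fraction field is $C_0((z))$ with $z^l=t$, for some $l\geq1$. The same holds for each conjugate $\sigma\fq$, with the same $l$.

Let $a(\fq)\in\BB(C_0)$ be $1/l$ times the trace of $T_1\bmod\fq$. It lifts $T_1(\eta)$. As $T_1$ is Galois invariant, $a(\sigma\fq)=\sigma a(\fq)$. By Lemma \ref{orbit}, there are $\sigma_1,\sigma_2,\ldots\in\Gamma_{\cH}$ such that the elements $a(\sigma_i\fq)$ are pairwise distinct modulo $t^2$. Choose $C_0[[t]]$-algebra maps
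$$\alpha_i:\cO(C_0)\to C_0[[z]],\qquad\ker\alpha_i=\sigma_i\fq,$$
and let $\lambda_i$ be the coefficient of $z^l$ in $\alpha_i(X_1)$. Then $a(\sigma_i\fq)\equiv[T_1^\flat]+\lambda_it$ modulo $t^2$, so the $\lambda_i$ are pairwise distinct. Moreover
\begin{equation}\label{translate}
[\alpha_i(\beta v)]\in\rho(\sigma_i)Y.
\end{equation}

Let $C'$ be the ultrapower of the abstract field $C_0$ along a nonprincipal ultrafilter on $\mathbb N$. The $\alpha_i$ define, coefficient by coefficient, a homomorphism $\alpha:\cO(C_0)\to C'[[z]]$. Each coefficient of $\alpha_i(\phi)$ is a polynomial, independent of $i$, in finitely many coefficients of the $\alpha_i(X_j)$. Hence $\alpha$ is the substitution $X_j\mapsto\alpha(X_j)$. The matrices $\rho(\sigma_i)$ define an element $\gamma\in\GL_h(C')$, and \eqref{translate} gives
\begin{equation}\label{translate-2}
[\alpha(\beta v)]\in\gamma Y.
\end{equation}

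The element $\lambda=(\lambda_i)\in C'$ does not lie in $C_0$, so it is transcendental over $C_0$. Extend it to a transcendence basis of $C'/C_0$. Let $C_1\subset C'$ be the algebraic closure of the field generated over $C_0$ by the other members of this basis. Then $\trdeg_{C_1}C'=1$, and $\partial=d/d\lambda$ is a derivation of $C'$ with constants $C_1$.

Let $\partial$ act coefficientwise on $L=C'((z))$, so that $L^\partial=C_1((z))$. The chain rule \eqref{chain} holds, and $\partial\alpha(X_1)\neq0$. The matrix $\alpha(\beta)$ has entries in $L^\partial$, and the entries of $\gamma$ are algebraic over $L^\partial(\lambda)$. By \eqref{translate-2}, the transcendence degree of $[\alpha(v)]$ over $L^\partial$ is at most $\dim Y+1\leq N-d$. This contradicts Lemma \ref{arcs}.
\end{proof}

\section{Limits of period relations}\label{S3}

\begin{theorem}\label{main}
For every $\delta$, the closure of $\Sigma_\delta$ in $S^{\an}$ contains no divisorial point.
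\end{theorem}

The proof occupies this section. Suppose that a divisorial point $\eta$ lies in the closure. Then there are a small affinoid $U$ containing $\eta$, a family $(x_i)_{i\in I}$ of points of $\Sigma_\delta\cap U$, and an ultrafilter on $I$ along which $x_i\to\eta$. All limits below are taken along this ultrafilter. Choose lifts $\tilde x_i:\widetilde A\to\CC_K$. Put $e=N-d-1$, and choose $\Q_p$-varieties $Y_i\ni\Pi(x_i)$ of dimension at most $e$ and degree at most $\delta$.

\subsection{Bounded families}
Let $\bA$ be the perfectoid $\CC_K$-algebra of bounded functions $I\to\CC_K$, and put $\bB=\BB(\bA)$. The quotient
$$C=\bA/\{a:\lim|a_i|=0\}$$
is a complete algebraically closed field. The lifts $\tilde x_i$ give a map $\widetilde A\to\bA$, and the composite $\widetilde A\to C$ lies over $\eta$. This composite factors through the completed algebraic closure $C_0\subset C$ of $\cH(\eta)$.

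By functoriality, $\bB$ maps to $\BB(C)$. For each $i$ it also maps to $B_{\dR}^+$, and we write this map as $b\mapsto b_i$. We need three facts.
\begin{itemize}
\item[(a)] If $b\in\bB$ and $b_i\in t^mB_{\dR}^+$ for all $i$, then $b\in t^m\bB$. This follows by induction on $m$, since $\bB/t=\bA$.
\item[(b)] Every ideal $\mathfrak a\subset\bA$ satisfies $\dim_C(\mathfrak a\otimes_{\bA}C)\leq1$. Indeed, finitely generated ideals of $\bA$ are principal: at each $i$, take the value of a generator of largest absolute value.
\item[(c)] The ring $\Z_p^I=W(\mathbb F_p^I)$ maps to $\bB$, compatibly with the projections. Its composite with $\bB\to\BB(C)$ sends a family to its limit in $\Z_p$.
\end{itemize}

For each $n$ and $i$, choose an idempotent endomorphism $\varepsilon_{n,i}$ of $\mathsf R_n$ whose kernel consists of the forms vanishing on $Y_i$. This is possible because that submodule is saturated. By Chardin's bound for Hilbert functions \cite{Cha},
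\begin{equation}\label{Hilbert}
\mathrm{rank}\,\varepsilon_{n,i}\leq b_n:=\delta\binom{n+e}{e}.
\end{equation}
By (c), these idempotents define an idempotent $\varepsilon_n$ of $\mathsf R_n\otimes\bB$. Put $\varepsilon_{n,\infty}=\lim\varepsilon_{n,i}$. The kernel of $\varepsilon_{n,\infty}$ consists of the limits of forms vanishing on the $Y_i$, so $\bigoplus_n\ker\varepsilon_{n,\infty}$ is an ideal. Its zero set is a $\Q_p$-subvariety $Y_\infty\subset\cF$, and \eqref{Hilbert} gives $\dim Y_\infty\leq e$. We will show that $J_{Y_\infty}$ is not the unit ideal.

\subsection{The fiber at $t=0$}
Define
$$\cN_n=\{\Phi\in\mathsf R_n\otimes\bB:\varepsilon_n(\Phi\circ\beta^{-1})=0\},\qquad\cN=\bigoplus_n\cN_n.$$
By (a), $\cN$ is the ideal of forms $\Phi$ such that $\Phi_i$ vanishes on $\beta_i^{-1}Y_i$ for every $i$. Let $Y_0$ be the projective variety over $C$ cut out by the image of $\cN$ under $\bB\to C$.

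Since $\beta$ has poles along $t=0$, the dimension may jump in passing from the $Y_i$ to $Y_0$. The next lemma shows that it jumps by at most one.

\begin{lemma}\label{jump}
We have $\dim Y_0\leq e+1=N-d$.
\end{lemma}

\begin{proof}
Choose $c$ such that $\beta$ and $\beta^{-1}$ act on Pl\"ucker vectors by matrices with entries in $t^{-c}\bB$. Let $\Lambda=\varepsilon_n(\mathsf R_n\otimes\bB)$. The map $\Phi\mapsto\varepsilon_n(\Phi\circ\beta^{-1})$ identifies $(\mathsf R_n\otimes\bB)/\cN_n$ with a module $Q$ satisfying
$$t^{cn}\Lambda\subset Q\subset t^{-cn}\Lambda.$$
In particular $Q\otimes_{\bB}C=(Q/t^{cn+1}\Lambda)\otimes_{\bB}C$.

Filter $Q/t^{cn+1}\Lambda$ by the images of the $Q\cap t^j\Lambda$, for $|j|\leq cn$. Each graded piece embeds in $\Lambda/t\Lambda$. Choosing $\Z_p$-bases of the images of the $\varepsilon_{n,i}$ embeds $\Lambda/t\Lambda$ in $\bA^{b_n}$. So we can refine the filtration to one with at most $(2cn+1)b_n$ graded pieces, each isomorphic to an ideal of $\bA$. By (b) and right exactness of the tensor product,
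$$\dim_C(Q\otimes_{\bB}C)\leq(2cn+1)b_n=O(n^{e+1}).$$
The left side bounds the Hilbert function of $Y_0$ in degree $n$.
\end{proof}

Let $J\subset\cO(\bA)=\bB[[X]]$ be the ideal generated by the $\Phi(v)$, for $\Phi\in\cN$ homogeneous. Define the noetherian ring
$$\mathcal R=\cO(C)/J\cO(C).$$

\begin{lemma}\label{vertical}
The ring $\mathcal R/t\mathcal R$ has finite length.
\end{lemma}

\begin{proof}
It is a quotient of $C[[X]]$. If it has positive dimension, normalize a one-dimensional quotient domain. This gives a local $C$-algebra map $\mathcal R/t\mathcal R\to C[[z]]$ under which some $X_j$ has nonzero image. Let $\alpha$ be its composite with $\cO(C)\to\mathcal R/t\mathcal R$, and take $\partial=d/dz$. The hypotheses of Lemma \ref{arcs} hold. But $[\alpha(v)]$ lies on $Y_0$, which is defined over the constants and has dimension at most $N-d$. This is a contradiction.
\end{proof}

\subsection{A Fitting ideal}
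The next lemma is where we use the points $x_i$. It needs no bound on their coordinates $\ev_{x_i}(X_j)$.

\begin{lemma}\label{length}
The ring $\mathcal R$ has infinite length.
\end{lemma}

\begin{proof}
Fix $m$, and let $M=\bB[[X]]/(J+(t,X)^m)$. This is a finitely generated $\bB$-module.

For each $i$, the map $\ev_{x_i}$ factors through a homomorphism $\bB[[X]]\to B_{\dR}^+$ extending $b\mapsto b_i$. By \eqref{special}, it sends $[v]$ to $\beta_i^{-1}\Pi(x_i)\in\beta_i^{-1}Y_i$, so it kills $J$. It also sends $(t,X)^m$ into $t^mB_{\dR}^+$.

If $b\in\bB$ annihilates $M$, then $b\in J+(t,X)^m$, and therefore $b_i\in t^mB_{\dR}^+$ for all $i$. By (a),
$$\mathrm{Fit}_0(M)\subset\mathrm{Ann}(M)\subset t^m\bB.$$
Fitting ideals commute with base change. So the module $M\otimes_{\bB}\BB(C)$ over the discrete valuation ring $\BB(C)$ has length at least $m$. This module is $\mathcal R/(t,X)^m$, and $m$ was arbitrary.
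\end{proof}

\noindent\textbf{Proof of Theorem \ref{main}.}
By Lemmas \ref{vertical} and \ref{length}, $t$ is not nilpotent in $\mathcal R$. Thus $\mathcal R[1/t]\neq0$.

Let $\Phi\in\ker\varepsilon_{n,\infty}$, and put $\widetilde\Phi=(1-\varepsilon_n)\Phi\in\mathsf R_n\otimes\bB$. With $c$ as in Lemma \ref{jump}, we have $t^{cn}\,\widetilde\Phi\circ\beta\in\cN_n$. By (c), the image of $\widetilde\Phi$ over $\BB(C)$ is $\Phi$. Hence $\Phi(\beta v)=0$ in $\mathcal R[1/t]$.

It follows that the map $\cO(C_0)[1/t]\to\mathcal R[1/t]$ sends $J_{Y_\infty}$ into the nilradical of a nonzero ring. So $J_{Y_\infty}$ is not the unit ideal. Since $\dim Y_\infty<N-d$, this contradicts Theorem \ref{generic}.\qed

\begin{corollary}\label{main-cor}
In any model of $S$, the reductions of the points of $\Sigma_\delta$ are nowhere dense in the special fiber. The same holds for the $p$-atypical points.
\end{corollary}

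\begin{proof}
The first statement follows from Theorem \ref{main} and Lemma \ref{models}. By Lemma \ref{degree}, a single set $\Sigma_\delta$ contains all the $p$-atypical points.
\end{proof}

\section{Applications to delta ranks and algebraic cycles}\label{S4}

In the two proofs below we may replace $K$ by the completion of its maximal unramified extension. So we assume that $k$ is algebraically closed.

\subsection{The sub-isocrystal generated by the differentials}
\mbox{}

\noindent\textbf{Proof of Theorem \ref{intro-3}.}
(1) Hypothesis (H) holds, with $N=g(g+1)/2$. Let $D'\subset D=H^1_{\mathrm{cris}}(A_{x,0})[1/p]$ be the sub-isocrystal which defines $r(A_x)$, and put $c'=2g-r(A_x)$. Then $c\leq c'\leq g$.

The quotient $D/D'$ has Hodge number $0$ and nonnegative slopes. Weak admissibility of $D$ forces its Newton number to be $0$. Hence $D'$ is a weakly admissible subobject, and it corresponds to a subrepresentation $V'\subset V_x$ of codimension $c'$.

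The Lagrangian subspace $\Pi(x)$ is contained in $V'\otimes B_{\dR}$. It therefore contains $V'^\perp$, which must be isotropic. The Lagrangians containing $V'^\perp$ form a $\Q_p$-variety of dimension
$$\frac{(g-c')(g-c'+1)}2\leq\frac{(g-c)(g-c+1)}2=N-cg+\binom c2<N-d.$$
Its degree depends only on $g$ and $c'$. Now apply Corollary \ref{main-cor}.

(2) Take for $\cS$ the moduli scheme of curves of genus $g$ with symplectic level $\ell$ structure, where $\ell\geq3$ is prime to $p$. The monodromy group is $\mathrm{Sp}_{2g}$, and $d=3g-3$. For $c=4$, the inequality $4g-6>3g-3$ holds when $g\geq4$. So part (1) applies.\qed

\begin{remark}\label{example}
The local conditions considered here do not in general come from endomorphisms. Let $p$ be odd, and let $E$ be an ordinary elliptic curve over $\mathbb F_p$. By Serre--Tate theory \cite{Kat}, the lifts of $E$ to $\Z_p$ form a free $\Z_p$-module of rank one. So the principally polarized lifts $A_Q$ of $E^g$ to $\Z_p$ are indexed by symmetric matrices $Q\in M_g(\Z_p)$. The representation $V_p(A_Q)$ is an extension of $g$ copies of one character by $g$ copies of another. Its extension class is $Q$ times a fixed class, which is nonzero on inertia.

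Hence $\nu\leq1$ for all these lifts. If $S$ has monodromy group $\mathrm{Sp}_{2g}$, has dimension less than $N-1$, and has a smooth model passing through $E^g$, then its $p$-atypical points are Zariski dense.

The inertia invariants of $V_p(A_Q)$ are $\ker Q$, so $A_Q$ has delta rank $g+\mathrm{rank}\,Q$. Take $g=2$ and $Q=\left(\begin{smallmatrix}1&\lambda\\ \lambda&\lambda^2\end{smallmatrix}\right)$, with $\lambda\in\Z_p$ transcendental over $\Q$. The delta rank is $3$. An isogeny factor which is a canonical lift would make the line $\ker Q$ rational over $\mathrm{End}(E)\otimes\Q$, so there is no such factor. This answers in the negative the question in \cite[\S1.1]{Pan} of whether delta rank below $2g$ forces a canonical lift factor.
\end{remark}

\subsection{Lifts of general hypersurfaces}
\mbox{}

\noindent\textbf{Proof of Theorem \ref{intro-4}.}
Let $\mathbb P$ be the projective space over $R$ of forms of degree $n$ in $w+2$ variables. A smooth hypersurface of this dimension and degree has no nonzero vector fields \cite[\S11.7]{KS}. So there is an open subscheme $\cS$ of a linear subspace of $\mathbb P$, with nonempty special fiber and parametrizing smooth hypersurfaces, such that $\mathrm{PGL}_{w+2}\times\cS\to\mathbb P$ is \'etale. By Hensel's lemma, every lift of a point $s_0\in\cS(k)$ is projectively equivalent to a point of $\cS(\cO_{\overline K})$ reducing to $s_0$. It therefore suffices to treat the family over $\cS$.

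The monodromy group is the special orthogonal group of primitive cohomology \cite{Bea}, and the period map is an immersion \cite[\S6.3]{Voi}. So (H) holds. Put $m=w/2$ and $a=\dim\Fil^{m+1}H$.

Let $j_i$ be the dimension in degree $i$ of the Jacobian ring of a smooth complex hypersurface. The $j_i$ are the coefficients of $(1+y+\dots+y^{n-2})^{w+2}$, so they are nondecreasing for $i\leq(w+2)(n-2)/2$. Since $n\leq2n-w-2\leq(w+2)(n-2)/2$, Griffiths' description of the Hodge numbers \cite[\S6.1]{Voi} gives
$$a\geq h^{w,0}+h^{w-1,1}=j_{n-w-2}+j_{2n-w-2}\geq1+j_n=1+d.$$

Let $\xi\neq0$ be a primitive class in $V_x(m)$ fixed by an open subgroup of the Galois group. The line it defines in $V_x$ lies in the step $\Fil^m$ of $\Pi(x)$, and so does the $m$th power of the hyperplane class. The flag $\Pi(x)$ is self-dual. Hence it is determined by an isotropic flag in primitive cohomology whose largest member, of dimension $a$, is orthogonal to $\xi$.

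Let $h'>2a$ be the rank of primitive cohomology. The isotropic $a$-planes form a variety of dimension $a(h'-a)-\binom{a+1}2$. Those which are orthogonal to $\xi$ and do not contain $\xi$ have codimension at least $a$. Those which contain $\xi$ occur only when $\xi$ is isotropic, and have codimension $h'-a-1\geq a$.

Thus $\Pi(x)$ lies on a $\Q_p$-variety of dimension at most $N-a<N-d$. Its degree is bounded, because over an algebraically closed field the orthogonal group has only two orbits on lines. Corollary \ref{main-cor} completes the proof.\qed

\end{document}
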